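# The Breuil–Mézard formula and Ihara avoidance for reductive groups when $\ell\neq p$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all linear relations among the mod $\ell$ cycles of the fixed-inertial-type loci in the moduli space of Langlands parameters, for every reductive group and every prime $\ell\ne p$. For tame parameters these relations are exactly the congruences between certain virtual characters of a finite reductive group. This gives an $\ell\neq p$ Breuil–Mézard formula, previously known only for $GL_n$. We deduce that Taylor's Ihara avoidance method works for all split reductive groups under a mild condition on $\ell$, although the lemma on which Taylor's argument rests is false for $GSp_6$. The main tool is a formula for the reduction of an arbitrary irreducible component in terms of nearby cycles.

## 1. Introduction

### 1.1. Setting

Let $F/\mathbb Q_p$ be finite with residue field $\mathbb F_q$, and let $\ell\ne p$ be any prime. Put $K=\overline{\mathbb Q}_\ell$, $\mathcal O=\overline{\mathbb Z}_\ell$ and $k=\mathcal O/\mathfrak m=\overline{\mathbb F}_\ell$. The letter $L$ denotes either $K$ or $k$. Sheaves and cycles have coefficients in $\Lambda=\overline{\mathbb Q}_p$.

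Let $H$ be a split reductive group over $\mathcal O$ of relative dimension $d$, with Borel subgroup $B=TU$. Let $\Gamma$ be a finite quotient of the tame Weil group, acting on $H$ and preserving $(B,T)$. It has generators $\sigma,\mathrm{Fr}$ with $\mathrm{Fr}\,\sigma\,\mathrm{Fr}^{-1}=\sigma^q$. Inside $H\rtimes\Gamma$ put
$$Y=H\sigma,\qquad \vartheta(x)=\mathrm{Fr}^{-1}x\,\mathrm{Fr},\qquad \phi:Y\to Y,\quad \phi(y)=\vartheta(y^q).$$
The moduli space of tame parameters is
$$X=\{(g,y)\in H\times Y: g\phi(y)g^{-1}=y\},$$
where $(g,y)$ stands for $\sigma\mapsto y$, $\mathrm{Fr}\mapsto \mathrm{Fr}\,g^{-1}$. It is flat of relative dimension $d$, with reduced generic fibre [DHKM].

A *type* over $L$ is an $H(L)$-conjugacy class $\tau\subset Y_L$ with $\phi(\tau)=\tau$. Let $X_\tau\subset X_L$ be its preimage. The connected components of the $X_\tau$, which we call *strata*, are irreducible. Their closures are exactly the irreducible components of $X_L$ [Sh3, §2].

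Let $\mathcal Z_L$ be the $\Lambda$-vector space with basis the irreducible components of $X_L$. Let $[X_\tau]$ be the sum of the components of type $\tau$. Taking the special fibre of the closure defines
$$\operatorname{sp}:\mathcal Z_K\to\mathcal Z_k,\qquad \operatorname{sp}[C]=\sum_{\bar C}m(C,\bar C)[\bar C].$$
The Breuil–Mézard problem is to describe the cycles $\operatorname{sp}[X_\tau]$ by representation theory.

### 1.2. Previous results

For $GL_n$, Shotton formulated and proved the $\ell\ne p$ Breuil–Mézard conjecture. He used global methods for $\ell>2$ [Sh1] and gave a local proof in the tame case [Sh2].

For unramified groups with smooth centre and simply connected derived group, he described $X$ generically along the components on which inertia is regular in a Levi subgroup containing the parameter [Sh3]. This misses components already for $U(3)$, $GSp_4$ and $GSp_6$. Cotner [Co] computed generic multiplicities on the regular locus without those hypotheses on the group. He notes that the conjecture has not been formulated beyond $GL_n$.

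Ihara avoidance is due to Taylor for $GL_n$ [Ta] and was carried out for $GSp_4$ in [BCGP, §7.4.5]. The difficulty for $GSp_{2n}$, $n>2$, is raised at the end of [Sh3].

A categorical local Langlands correspondence with integral coefficients is expected to imply statements of Breuil–Mézard type. Zhu [Zh] proved the tame correspondence for unramified groups with $\overline{\mathbb Q}_\ell$-coefficients. We use no form of the correspondence.

### 1.3. New results

Let $A$ be the quotient of $T\sigma$ by $T$-conjugation. It is a torsor under the torus $T/(1-\sigma)T$. Both $\phi$ and $W:=W(H,T)^\sigma$ act on $A$. Put
$$\mathcal P_L=\{(w,t)\in W\times A(L): w\phi(t)=t\}/W,\qquad v\cdot(w,t)=(vw\vartheta(v)^{-1},vt).$$
The fixed scheme of $w\phi$ is a torsor under the kernel of the isogeny $a\mapsto w\vartheta(a^q)a^{-1}$, so it is finite and flat over $\mathcal O$. Reduction therefore gives a surjection $\mathcal P_K\to\mathcal P_k$, written $(w,t)\mapsto(w,\bar t)$.

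In §3 we attach to $(w,t)\in\mathcal P_L$ a *Springer cycle* $\zeta_L(w,t)\in\mathcal Z_L$. Its coefficient on the stratum through $(g,y)$ is the trace of $g\vartheta$, twisted by the Springer action of $w$, on the cohomology of the $t$-part of the Springer fibre of $y$.

**Theorem A.**

1. *The cycles $\zeta_K(w,t)$, for $(w,t)\in\mathcal P_K$, are linearly independent. Their span contains $[X_\tau]$ for every type $\tau$ over $K$.*
2. *The cycle $\operatorname{sp}\zeta_K(w,t)$ depends only on $(w,\bar t)\in\mathcal P_k$. The resulting cycles, indexed by $\mathcal P_k$, are linearly independent.*

This determines all linear relations among the $\operatorname{sp}[X_\tau]$. It does so for wild types as well (§4.2).

Now let $G$ be a quasi-split tamely ramified group over $F$, with $L$-group $H\rtimes\Gamma$. Let $\mathsf G/\mathbb F_q$ be the reductive quotient of the parahoric at a vertex that remains special over $F^{\rm nr}$. If $G$ is unramified, one may take the special fibre of a reductive model.

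The set $\mathcal P_K$ indexes the Deligne–Lusztig characters $\mathsf R(w,t)$ of $\mathsf G(\mathbb F_q)$, which we normalise to have positive degree. Their linear combinations are called *uniform*. Let $\mathcal R_L$ be the Grothendieck group of $L[\mathsf G(\mathbb F_q)]$-modules, tensored with $\Lambda$. Let $\operatorname{red}:\mathcal R_K\to\mathcal R_k$ be the decomposition map. Define
$$\operatorname{cyc}:\mathcal R_K\to\mathcal Z_K,\qquad \operatorname{cyc}(\chi)=\frac1{|W|}\sum_{w\phi(t)=t}\langle\chi,\mathsf R(w,t)\rangle\,\zeta_K(w,t).$$

**Theorem B (Breuil–Mézard formula).** *Let $\ell\neq p$ be arbitrary.*

1. *There is a unique linear map $\overline{\operatorname{cyc}}:\mathcal R_k\to\mathcal Z_k$ with $\operatorname{sp}\circ\operatorname{cyc}=\overline{\operatorname{cyc}}\circ\operatorname{red}$.*
2. *For each type $\tau$ over $K$ there is a unique uniform $\Theta_\tau$ with $\operatorname{cyc}\Theta_\tau=[X_\tau]$. Hence*
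$$\operatorname{sp}[X_\tau]=\sum_V[\operatorname{red}\Theta_\tau:V]\;\overline{\operatorname{cyc}}(V),$$
*where $V$ runs over the simple $k[\mathsf G(\mathbb F_q)]$-modules.*
3. *We have $\sum a_\tau\operatorname{sp}[X_\tau]=0$ if and only if $\sum a_\tau\operatorname{red}\Theta_\tau=0$.*

Both theorems rest on a result about individual components. An equivariant complex $\mathcal F$ with a map $\phi^*\mathcal F\to\mathcal F$ (a *Weil complex*, §2.1) has a trace cycle $[\mathcal F]$. These cycles span $\mathcal Z_L$. Let $\Psi$ denote nearby cycles.

**Theorem C.** *There is an automorphism $\Upsilon$ of $\mathcal Z_k$ such that*
$$\operatorname{sp}[\mathcal F]=\Upsilon[\Psi\mathcal F]$$
*for every Weil complex $\mathcal F$ over $K$. If $\bar C$ has type $\tau$, then $\Upsilon[\bar C]$ is $e_{\bar C}[\bar C]$ plus a combination of components whose types lie in the boundary of $\tau$. Here $e_{\bar C}$ is a positive integer, equal to $1$ if the elements of $\tau$ have smooth centralizer.*

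For Ihara avoidance take $\Gamma=1$ and $q\equiv1 \pmod \ell$. Write parameters as pairs $(\Phi,\Sigma)$ with $\Phi\Sigma\Phi^{-1}=\Sigma^q$. Assume that
$$\ell\nmid|\pi_0Z_H(x)|\quad\text{for every unipotent }x\in H(K).\tag{$*$}$$
This holds if $\ell$ is good for $H$ and prime to $|\pi_0Z(H_K)|$. For example, it holds for $GSp_{2n}$ and every odd $\ell$.

Fix $t\in T(\mathcal O)$ with $t^q=t$, $\bar t=1$ and $Z_{H_K}(t)=T_K$. Such a $t$ exists once $q-1$ is divisible by a large enough power of $\ell$. Let $E/\mathbb Q_\ell$ be finite and sufficiently large, with uniformizer $\varpi$. Let $R$ be the completed local ring of $X_{\mathcal O_E}$ at the trivial mod $\varpi$ parameter. For $s\in\{1,t\}$, let $R^s$ be the quotient of $R$ on which $\Sigma$ and $s$ have the same image in $H/\!/H$. Thus $R^1/\varpi=R^t/\varpi$.

For a unipotent class $\tau\subset H_K$ put $b_\tau=\dim H^*(\mathcal B_x)>0$, where $\mathcal B_x$ is the Springer fibre of $x\in\tau$.

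**Theorem D (Ihara avoidance).**

1. *$\operatorname{Spec}R^t[1/\ell]$ is geometrically irreducible. $\operatorname{Spec}R^1[1/\ell]$ has exactly one irreducible component of each unipotent type $\tau$, and it is geometrically irreducible. Write $R_t$ and $R_\tau$ for the corresponding integral quotients of $R$.*
2. *The cycles $[R_\tau/\varpi]$ are linearly independent, and $[R_t/\varpi]=\sum_\tau b_\tau[R_\tau/\varpi]$.*
3. *Take finitely many such data, indexed by $v$. Let $P$ be a geometrically integral, flat, complete noetherian local $\mathcal O_E$-algebra with the same residue field. Let $M^1$ and $M^t$ be finite $\varpi$-torsion-free modules over $P\,\widehat\otimes\,\widehat\bigotimes_vR_v^1$ and $P\,\widehat\otimes\,\widehat\bigotimes_vR_v^{t_v}$ respectively, with $M^1/\varpi\cong M^t/\varpi$. Then the multiplicity of $M^1$ along the component $(\tau_v)_v$ is $\prod_v b_{\tau_v}$ times the generic multiplicity of $M^t$. In particular, if the support of $M^1[1/\ell]$ contains one irreducible component, it contains them all.*

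Taylor obtains the last conclusion for $GL_n$ from the fact that each minimal prime of $R^1/\varpi$ contains a unique minimal prime of $R^1$. In §6 we show that this fact fails for $GSp_6$.

**Scope and credit.** The map $\operatorname{cyc}$ factors through the projection to uniform characters. The characters $\Theta_\tau$ and the cycles $\overline{\operatorname{cyc}}(V)$ have rational coefficients. We do not claim that they are integral or effective. Nor do we identify $\operatorname{cyc}$ with multiplicities in $L$-packets in general; see §4.1 for some comparisons.

The Springer cycles are inspired by Zhu's spectral Deligne–Lusztig induction [Zh]. Section 3.1 follows the method of Lusztig and Borho–MacPherson [BM]. The reading of Ihara avoidance as an identity of cycles is from [Sh1, §4.3].

## 2. Specialization and nearby cycles

### 2.1. Weil complexes

Embed $H\rtimes\Gamma$ in some $GL_n$ and put $m=q^{n!}-1$. Let $Y^\flat\subset Y$ be the closed subscheme defined by $(y^m-1)^n=0$.

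**Lemma 2.1.** *$Y^\flat_L$ contains every type and is a finite union of conjugacy classes. The map $\phi$ restricts to an automorphism of $Y^\flat_L$, and $\phi:Y_L\to Y_L$ is étale near $Y_L^\flat$.*

*Proof.* If $y$ lies in a type, the $q$th power map permutes its eigenvalues, so $y\in Y^\flat$. There are finitely many semisimple classes of order dividing $m$. A possibly disconnected reductive group has finitely many unipotent classes [Sp]. This proves the first sentence.

Since $q$ is a unit in $L$ and is prime to $m$, the map $z\mapsto z^q$ is an automorphism of $L[z]/(z^m-1)^n$. Hence $\phi$ is a closed immersion of the noetherian scheme $Y^\flat_L$ into itself, and so is an automorphism.

The differential of the $q$th power map at $y$ is $\sum_{0\le i<q}\operatorname{Ad}(y)^i$. This is invertible when the eigenvalues of $\operatorname{Ad}(y)$ are roots of unity of order prime to $p$. ∎

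A *Weil complex* over $L$ is an $H$-equivariant bounded constructible complex $\mathcal F$ on $Y^\flat_L$ with an equivariant morphism $u:\phi^*\mathcal F\to\mathcal F$. Here we use that $\phi$ is equivariant along $\vartheta$. A point $(g,y)\in X(L)$ gives an endomorphism
$$\mathcal F_y=\mathcal F_{g\phi(y)g^{-1}}\cong\mathcal F_{\phi(y)}\xrightarrow{u}\mathcal F_y .$$
The cohomology sheaves of $\mathcal F$ are lisse on each class, so the alternating trace of this endomorphism is constant on each stratum. These traces are, by definition, the coefficients of $[\mathcal F]\in\mathcal Z_L$.

Call $(\tau,\mathcal L)$ a *stable pair* if $\tau$ is a type and $\mathcal L$ is an irreducible equivariant local system on $\tau$ with $\phi^*\mathcal L\cong\mathcal L$. Fix one such isomorphism for each stable pair, taking the identity for constant sheaves. Write $\mathcal L_!$ for the extension by zero. In particular $[(\Lambda_\tau)_!]=[X_\tau]$.

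**Lemma 2.2.** *The cycles $[\mathcal L_!]$, indexed by stable pairs, form a basis of $\mathcal Z_L$. So do the cycles $[IC(\tau,\mathcal L)]$.*

*Proof.* Fix $(g_0,y)\in X_\tau$. By Lemma 2.1, $\psi=\operatorname{Ad}(g_0)\circ\vartheta$ is an automorphism of $Z_H(y)$. The fibre of $X$ over $y$ is $Z_H(y)g_0$. The strata of $X_\tau$ correspond to the $\psi$-twisted conjugacy classes of $\pi_0Z_H(y)$.

Stable pairs on $\tau$ correspond to the $\psi$-stable irreducible representations of this finite group, and their traces are the twisted characters. These form a basis of the twisted class functions. The second assertion follows by triangularity. ∎

Let $j$ and $i$ denote the inclusions of the generic and special fibres. For a separated finitely presented $\mathcal O$-scheme, $j^*$ is an equivalence from universally locally acyclic (ULA) complexes to constructible complexes on the generic fibre, with inverse $Rj_*$ [HS, Theorem 1.7]. We put $\Psi=i^*Rj_*$. By smooth base change and adjunction, $\Psi$ takes Weil complexes to Weil complexes.

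### 2.2. Local terms

Let $V$ be a separated $L$-scheme of finite type, $V^\circ\subset V$ an open subscheme, and $f:V^\circ\to V$ a morphism. Let $v:f^*\mathcal G\to\mathcal G|_{V^\circ}$ be a map of constructible complexes. Each isolated fixed point $y$ has a Lefschetz–Verdier local term $\operatorname{LT}_y(v)\in\Lambda$. We use four known properties.

* **(L1)** The local term depends only on a neighbourhood of $y$ and is unchanged by pushforward along $f$-stable closed immersions. It is linear in $v$ and additive for finite filtrations preserved by $v$ [SGA5, III §4], [V1].
* **(L2)** If $V$ is smooth and $\mathcal G$ is lisse near $y$, then $\operatorname{LT}_y(v)$ is $\operatorname{tr}(v_y)$ times the length of the fixed scheme at $y$ [SGA5, III §4].
* **(L3)** If $df-1$ is invertible on the Zariski tangent space $T_yV$, then $\operatorname{LT}_y(v)=\operatorname{tr}(v_y)$ [V2, §4].
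* **(L4)** Suppose that the data are defined over $\mathcal O$ and that $\mathcal G$ is ULA. Let $D$ be open and closed in the fixed scheme and finite over $\mathcal O$, with a single closed point $\bar y$. Then $\operatorname{LT}_{\bar y}(v_k)=\sum_{y\in D(K)}\operatorname{LT}_y(v_K)$.

For (L4), the relative trace class commutes with base change, and its integral over $D$ is an element of $H^0(\operatorname{Spec}\mathcal O,\Lambda)=\Lambda$. See [LZ, §2], and [HS, §3] for these coefficients and this base.

### 2.3. Transversal graphs

The next lemma turns the multiplicities $m(C,\bar C)$ into counts of transversal fixed points.

**Lemma 2.3.** *Let $\bar C$ be a component of $X_k$. There are a point $\bar x=(\bar g,\bar y)$ of its stratum, an open neighbourhood $Y^\circ\subset Y$ of $\bar y$, and an $\mathcal O$-morphism $\gamma:Y^\circ\to H$ with $\gamma(\bar y)=\bar g$, such that $f(y)=\gamma(y)\phi(y)\gamma(y)^{-1}$ has the following properties.*

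1. *The graph of $\gamma$ meets $\bar C_{\rm red}$ transversally at $\bar x$.*
2. *The local scheme $D$ of $\operatorname{Fix}(f)$ at $\bar y$ is finite over $\mathcal O$, and $D_K$ is reduced.*
3. *For each component $C$ of $X_K$, exactly $m(C,\bar C)$ of the points $(\gamma(y),y)$, $y\in D(K)$, lie in the stratum of $C$.*

*Proof.* Write $\mathcal C$ for the closure of $C$ in $X$. Its special fibre is set-theoretically a union of components of $X_k$. Choose $\bar x$ general on $\bar C$, so that:

* it lies on no other component;
* $\bar C_{\rm red}$ is smooth at $\bar x$;
* every $\mathcal C_k$ passing through $\bar x$ is Cohen–Macaulay there.

A translate of the big cell gives an open immersion $\xi$ of a neighbourhood of $\bar g$ into $\mathbb A^d_{\mathcal O}$. The graph of a general linear map $T_{\bar y}Y_k\to T_{\bar g}H_k$ is complementary to the $d$-dimensional space $T_{\bar x}\bar C_{\rm red}$. We can therefore choose $\gamma_0:Y\to\mathbb A^d_{\mathcal O}$ such that
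$$h(g,y)=\xi(g)-\gamma_0(y)$$
vanishes at $\bar x$ and is étale on $\bar C_{\rm red}$ at $\bar x$.

The scheme $X_K$ is reduced of dimension $d$ in characteristic zero. So for $a$ in a dense open subset of $\mathbb A^d_K$, the fibre $X_K\cap h^{-1}(a)$ is finite and reduced, and each of its points lies on only one component. Since $\mathfrak m^d$ is Zariski dense, we can choose such an $a\in\mathfrak m^d$. Put $\gamma=\xi^{-1}\circ(\gamma_0+a)$ where this is defined. Then $\operatorname{Fix}(f)=X\cap h^{-1}(a)$. This proves (1) and (2), since $\mathcal O$ is henselian.

Suppose $\bar x\in\mathcal C_k$. The coordinates of $h$ form a regular sequence in $\mathcal O_{\mathcal C_k,\bar x}$. By (1) and the associativity formula for multiplicities, the quotient has length $m(C,\bar C)$. Hence $\mathcal C\cap D$ is finite and flat of that rank, with reduced generic fibre. This proves (3). ∎

### 2.4. Proof of Theorem C

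Fix $\bar C$ and the data of Lemma 2.3. The map $f$ sends $Y^\circ\cap Y^\flat$ into $Y^\flat$. For every Weil complex $\mathcal F$, equivariance and $u$ give a map $f^*\mathcal F\to\mathcal F$. We write $\operatorname{LT}_y(\mathcal F)$ for its local terms.

Let $\mathcal F$ be a Weil complex over $K$. At $y\in D(K)$ the map $df-1$ is invertible on $T_yY_K$, because $D_K$ is reduced. It is then also invertible on $T_yY^\flat_K$. By Lemma 2.3(3), (L3) and (L4),
$$\text{coefficient of $\bar C$ in }\operatorname{sp}[\mathcal F]=\sum_{y\in D(K)}\operatorname{LT}_y(\mathcal F)=\operatorname{LT}_{\bar y}(\Psi\mathcal F).\tag{2.1}$$

Using Lemma 2.2, define a linear form $\lambda_{\bar C}$ on $\mathcal Z_k$ by $\lambda_{\bar C}[\mathcal L_!]=\operatorname{LT}_{\bar y}(\mathcal L_!)$ for stable pairs. We claim that
$$\operatorname{LT}_{\bar y}(\mathcal G)=\lambda_{\bar C}[\mathcal G]\quad\text{for every Weil complex $\mathcal G$ over $k$.}\tag{2.2}$$
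Both sides are additive in filtrations. The truncation filtration reduces us to sheaves. Next, filter by the extensions by zero from the open unions of classes of dimension at least $i$. These open sets are preserved by the automorphism $\phi$. We are thus reduced to a direct sum of sheaves $\mathcal L_!$, with $\mathcal L$ irreducible on classes of a fixed dimension.

Now $u$ is a matrix, and only its diagonal entries contribute to either side. Each diagonal entry is zero or a scalar multiple of the isomorphism fixed for a stable pair. This proves (2.2).

Put $\Upsilon(z)=\sum_{\bar C}\lambda_{\bar C}(z)[\bar C]$. Then (2.1) and (2.2) give $\operatorname{sp}[\mathcal F]=\Upsilon[\Psi\mathcal F]$.

Let $(\tau,\mathcal L)$ be a stable pair. If $\bar y$ is not in the closure of $\tau$, then $\operatorname{LT}_{\bar y}(\mathcal L_!)=0$. If $\bar y\in\tau$, then (L1) and (L2) show that this local term is $e_{\bar C}$ times the trace at $\bar x$, where $e_{\bar C}\geq1$ is the length of $\operatorname{Fix}(f|_\tau)$ at $\bar y$. So $\Upsilon$ has the stated triangular form, and it is invertible.

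If $Z_H(\bar y)$ is smooth, then so is $X_\tau$, and Lemma 2.3(1) gives $e_{\bar C}=1$. ∎

## 3. Springer cycles

### 3.1. The sheaves

Put
$$\widetilde Y=H\times^BB\sigma=\{(y,B'):yB'y^{-1}=B'\}.$$
It has a proper map $\pi:\widetilde Y\to Y$ and a smooth map $\nu:\widetilde Y\to A$. Let $\mathcal S=R(\pi,\nu)_*\Lambda$, a complex on $Y\times A$, with its unit map $\Lambda\to\mathcal S$.

For a point $t$ of $A$, let $\widetilde Y_t=\nu^{-1}(t)$ and let $\mathcal S_t$ be the restriction of $\mathcal S$ to $Y\times\{t\}$. Its stalk at $y$ is the cohomology of $\mathcal B_{y,t}=\pi^{-1}(y)\cap\widetilde Y_t$.

Put $r=\dim A_L$, and let $S$ be the maximal subtorus of $T^\sigma$. Since $S$ contains a regular cocharacter, $W$ acts faithfully on $S$, and hence on $A$.

Work over $L$. Two Borel subgroups normalised by the same $y\in Y$ have relative position in $W$. So $\widetilde Y\times_Y\widetilde Y$ is stratified by the varieties
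$$\mathrm{St}_w=H\times^{B_w}B_w\sigma,\qquad B_w=B\cap wBw^{-1},\quad w\in W.\tag{3.1}$$
On $\mathrm{St}_w$ the two maps to $A$ satisfy $\nu_2=w^{-1}\nu_1$. Every fibre of $\nu_1$ on $\mathrm{St}_w$ is irreducible of dimension $d-r$.

**Lemma 3.1.** *Over $L$, the image $Y'$ of $(\pi,\nu)$ is stable under the action of $W$ on the factor $A$, and $\mathcal S[d]=IC(Y')$.*

*Proof.* By (3.1) and faithfulness, the complement of the diagonal in $\widetilde Y\times_{Y\times A}\widetilde Y$ has dimension less than $d$. Thus $(\pi,\nu)$ is small and generically injective, which gives $\mathcal S[d]=IC(Y')$.

Let $\mathfrak o$ be a $\sigma$-orbit of positive roots, and let $x\in T$. On the sum of the root spaces in $\mathfrak o$, the operator $\operatorname{Ad}(x\sigma)^{|\mathfrak o|}$ is a nonzero constant times $\prod_{\alpha\in\mathfrak o}\alpha(x)$. So a general $a\in T\sigma$ has no eigenvalue $1$ on $\operatorname{Lie}U$, and the conjugation map $U\times T\sigma\to B\sigma$ is dominant. Hence $Y'$ is the closure of $\{(hah^{-1},[a]):h\in H,\ a\in T\sigma\}$, which is $W$-stable. ∎

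Over $L$ there is therefore a unique isomorphism $\alpha_w:(1\times w)^*\mathcal S\to\mathcal S$ compatible with the unit maps. These isomorphisms make $\mathcal S$ equivariant under $W$.

The complex $\mathcal S$ is ULA over $\mathcal O$. So $\alpha_w$ extends uniquely from $K$ to $\mathcal O$, compatibly with the unit maps. Its special fibre is therefore the $\alpha_w$ defined over $k$.

**Lemma 3.2.** *Let $t\in A(L)$ have stabilizer $W_t$. Then $\mathcal S_t[d-r]$ is a semisimple perverse sheaf, and the $\alpha_w$, $w\in W_t$, form a basis of $\operatorname{End}(\mathcal S_t)$. If $t'\notin Wt$, then $\mathcal S_t$ and $\mathcal S_{t'}$ have disjoint supports.*

*Proof.* By (3.1), $\widetilde Y_t\times_Y\widetilde Y_t$ has $|W_t|$ irreducible components, all of dimension $d-r$. So $\widetilde Y_t\to Y$ is semismall. The decomposition theorem gives semisimplicity, and $\dim\operatorname{End}(\mathcal S_t)=|W_t|$ as in [BM]. The last assertion also follows from (3.1). It remains to prove that the $\alpha_w$ are linearly independent.

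For $a\in T\sigma$, the point $(a,B)\in\widetilde Y$ is fixed by $S$. Restriction to it gives a map
$$\operatorname{res}:H_H^*(Y\times A,\mathcal S)=H^*_H(\widetilde Y)\to H_S^*(\mathrm{pt})=\operatorname{Sym}(X^*(S)\otimes\Lambda).$$
This map is independent of $a$, since $T\sigma$ is connected. It is surjective, as one sees from Chern classes of line bundles on $H/B$.

It is also $W$-equivariant. To see this, take $a$ general. The unit map then identifies $\mathcal S$ with the constant sheaf on $Y'$ near each point $(a,w[a])$. A representative $\dot w$ of $w$ carries that point to $(a',[a'])$, where $a'=\dot wa\dot w^{-1}$, and it acts on $S$ by $w$.

Now take $a$ with $[a]=t$. Then $\operatorname{res}$ factors through $H_H^*(Y,\mathcal S_t)$. So an element of $\Lambda[W_t]$ that acts by zero on $\mathcal S_t$ acts by zero on $\operatorname{Sym}(X^*(S)\otimes\Lambda)$. It is zero, by linear independence of distinct automorphisms. ∎

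Consequently
$$\mathcal S_t[d-r]=\bigoplus_{\epsilon\in\operatorname{Irr}W_t}\epsilon\otimes IC_{t,\epsilon},$$
where the $IC_{t,\epsilon}$ are simple and pairwise non-isomorphic.

### 3.2. The cycles

The map $(y,B')\mapsto(\phi y,\vartheta B')$ on $\widetilde Y$ covers $\phi\times\phi$. It induces $\beta:(\phi\times\phi)^*\mathcal S\to\mathcal S$. Put
$$\beta_w=\beta\circ(\phi\times\phi)^*\alpha_w:\ (\phi\times w\phi)^*\mathcal S\to\mathcal S.$$
This map is defined over $\mathcal O$ and is compatible with the unit maps.

Over $L$, restrict to the open subset of $Y$ where $\phi$ is étale. There the source and target are shifted intersection complexes, so $\beta_w$ is the only map compatible with the units. On this open subset we therefore have
$$\beta_{vw}=\beta_w\circ(\phi\times w\phi)^*\alpha_v,\qquad \beta_{w\vartheta(v)}=\alpha_v\circ(1\times v)^*\beta_w.\tag{3.2}$$

Suppose $w\phi(t)=t$, and let $a\in T\sigma$ lift $t$. Then $a$ lies in a type, and every element of $Ua$ has the same eigenvalues as $a$. So $\mathcal S_t$ is supported on $Y^\flat$. Restricting $\beta_w$ to $Y^\flat\times\{t\}$ gives $u_{w,t}:\phi^*\mathcal S_t\to\mathcal S_t$.

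**Definition.** $\zeta_L(w,t)=[(\mathcal S_t,u_{w,t})]$.

By Lemma 2.1 and (3.2), this cycle depends only on the class of $(w,t)$ in $\mathcal P_L$. Over $K\cong\mathbb C$ the same construction works with sheaves of $\mathbb Q$-vector spaces, so $\zeta_K(w,t)$ has rational coefficients.

**Proposition 3.3.** *The cycles $\zeta_L(w,t)$, $(w,t)\in\mathcal P_L$, are linearly independent. For fixed $t$, they span the same space as the trace cycles of the $\phi$-stable sheaves $IC_{t,\epsilon}$.*

*Proof.* We first show that $u_{w,t}$ is an isomorphism. For $y\in Y^\flat$, the elements $y$ and $y^q$ generate the same closed subgroup, so they normalise the same Borel subgroups. If $t'\in\nu(\pi^{-1}(y))$, then a lift $a'\in T\sigma$ of $t'$ lies in $Y^\flat$. If moreover $\phi(t')=\phi(t)$, then $\phi(a')$ and $\phi(a)$ are $T$-conjugate, so $t'=t$ by Lemma 2.1. Hence $\vartheta$ identifies the varieties $\mathcal B_{y,t}$ and $\mathcal B_{\phi y,\phi t}$, as required.

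The solutions $w'$ of $w'\phi(t)=t$ form the coset $W_tw$. By (3.2) and Lemma 3.2, the maps $u_{w',t}$ form a basis of $\operatorname{Hom}(\phi^*\mathcal S_t,\mathcal S_t)$. This proves the second assertion.

By (3.2), the isomorphism $u_{w,t}$ intertwines the actions of $W_t$ through the automorphism $\theta(v)=w\vartheta(v)w^{-1}$. So $IC_{t,\epsilon}$ is $\phi$-stable exactly when $\epsilon$ is $\theta$-stable. By Lemma 2.2, the dimension of the span is the number of such $\epsilon$.

That number equals the number of $\theta$-twisted conjugacy classes in $W_t$. This is the number of elements of $\mathcal P_L$ above the orbit $Wt$. The corresponding cycles are therefore linearly independent. Cycles attached to different orbits involve disjoint sets of components. ∎

**Proposition 3.4.** *For every type $\tau$ over $K$, the cycle $[X_\tau]$ is a linear combination of the $\zeta_K(w,t)$.*

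*Proof.* We use the following fact about a connected reductive group in characteristic zero:

> The extension by zero of the constant sheaf on a unipotent class has only summands of the Springer sheaf as perverse composition factors.

Indeed, every constant local system occurs in the Springer correspondence. The cohomology sheaves of the Springer sheaf involve only local systems that occur in the Springer correspondence [Lu, Theorem 24.8]. The fact follows by induction on the dimension of the class.

By [St, 7.5], $\tau$ has an element whose semisimple part $a$ lies in $T\sigma$. Put $t=[a]$. Since $\phi(a)$ is conjugate to $a$, (3.1) gives $w\phi(t)=t$ for some $w$.

The group $M=Z_H(a)^\circ$ is reductive, with Borel subgroup $B\cap M$ and maximal torus $S$ [DM, Théorème 1.8]. The group $T^\sigma$ fixes $S$ pointwise, so it acts on $M$ by inner automorphisms. Put $M'=T^\sigma M$, and let $\mathcal U_M$ be the unipotent variety of $M$.

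The semisimple part of an element of $Ua$ is $U$-conjugate to $a$. Jordan decomposition therefore gives an isomorphism $H\times^{Z_B(a)}Z_U(a)\cong\widetilde Y_t$, where $Z_B(a)=T^\sigma Z_U(a)$. So $\pi$ factors as
$$\widetilde Y_t\longrightarrow H\times^{M'}\mathcal U_M\xrightarrow{\ e\ }Y,\qquad e(h,x)=haxh^{-1}.$$
The first map is the pullback of the Springer resolution along the smooth map to $[\mathcal U_M/M_{\rm ad}]$. The map $e$ is quasi-finite. It is also proper, because the first map is surjective and the composite is proper. Over $\tau$ it is a surjective finite étale cover.

Hence $(\Lambda_\tau)_!$ is a direct summand of $e_*e^*(\Lambda_\tau)_!$. The sheaf $e^*(\Lambda_\tau)_!$ is pulled back from a sum of extensions by zero of constant sheaves on unipotent classes of $M$. The functor $e_*$ is perverse exact. By the fact above, every perverse composition factor of $(\Lambda_\tau)_!$ is some $IC_{t,\epsilon}$.

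The perverse truncations and the socle filtrations are preserved by $u$. So $[X_\tau]$ is a combination of the trace cycles of the $\phi$-stable $IC_{t,\epsilon}$. Proposition 3.3 completes the proof. ∎

**Proof of Theorem A.** Part (1) is Propositions 3.3 and 3.4.

For (2), a point $t\in A(K)$ fixed by $w\phi$ extends to $\mathcal O$. Then $\widetilde Y_t$ is smooth over $\mathcal O$ and proper over $Y$, so $\mathcal S_t$ is ULA. The map $u_{w,t}$ is defined over $\mathcal O$ and has special fibre $u_{w,\bar t}$. Hence $\Psi(\mathcal S_t,u_{w,t})=(\mathcal S_{\bar t},u_{w,\bar t})$, and Theorem C gives
$$\operatorname{sp}\zeta_K(w,t)=\Upsilon\,\zeta_k(w,\bar t).\tag{3.3}$$
Now use Proposition 3.3 over $k$ and the invertibility of $\Upsilon$. ∎

## 4. The Breuil–Mézard formula

**Proof of Theorem B.** Here $\Gamma$ preserves a pinning, so $A$ is a torus with origin $[\sigma]$, fixed by $W$ and $\phi$. By Bruhat–Tits theory, $\mathsf G$ has Weyl group $W$ and a maximal torus with cocharacter lattice $X^*(T)^\sigma=X^*(A)$. Frobenius acts on this lattice by $\phi^*$.

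Let $\mathsf T_w\subset\mathsf G$ be a maximal torus on whose cocharacters Frobenius acts by $(w\phi)^*$. After the usual choice of roots of unity,
$$A^{w\phi}=\operatorname{Spec}\mathcal O[\mathsf T_w(\mathbb F_q)].$$
So $t$ is a character of $\mathsf T_w(\mathbb F_q)$ and $\bar t$ is its reduction. The set $\mathcal P_K$ is the set of $\mathsf G(\mathbb F_q)$-conjugacy classes of pairs consisting of a maximal torus and a character. We have $\mathsf R(w,t)=\pm R_{\mathsf T_w}^{\mathsf G}(t)$, with a sign depending only on $w$.

By [DL, Theorem 6.8], the characters $\mathsf R(w,t)$ for distinct elements of $\mathcal P_K$ are orthogonal, and $\langle\mathsf R(w,t),\mathsf R(w,t)\rangle=|\operatorname{Stab}_W(w,t)|$. Therefore
$$\operatorname{cyc}\mathsf R(w,t)=\zeta_K(w,t).\tag{4.1}$$

The character formula [DL, Theorem 4.2] has two consequences. First, $\operatorname{red}\mathsf R(w,t)$ depends only on $(w,\bar t)$. Second, $\Pi(w,\bar t)=\sum_{t\mapsto\bar t}\mathsf R(w,t)$ vanishes on elements of order divisible by $\ell$.

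By (3.3),
$$\operatorname{sp}\operatorname{cyc}(\chi)=\frac1{|W|}\sum_{w\phi(\bar t)=\bar t}\langle\chi,\Pi(w,\bar t)\rangle\,\Upsilon\zeta_k(w,\bar t).$$
The right side depends only on the values of $\chi$ at $\ell$-regular elements, that is, only on $\operatorname{red}\chi$. Since $\operatorname{red}$ is surjective, this proves (1). Part (2) follows from (4.1) and Theorem A(1).

One implication in (3) follows from (1). For the other, let $\chi=\sum c_{w,t}\mathsf R(w,t)$ satisfy $\operatorname{sp}\operatorname{cyc}\chi=0$. By Theorem A(2), the coefficients $c_{w,t}$ sum to zero over each fibre of $\mathcal P_K\to\mathcal P_k$. Hence $\operatorname{red}\chi=0$. ∎

### 4.1. Examples

These comparisons are not used below.

* If $W_t=1$ and $\tau$ is the semisimple class attached to $t$, then $\Theta_\tau$ is the irreducible character $\mathsf R(w,t)$.
* For $GL_n$, every character is uniform and the cohomology of a Springer fibre is a Young permutation module. The coefficients of $\operatorname{cyc}$ are then the products of Kostka numbers in [Sh1], and Theorem B gives Shotton's tame theorem.
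* For split $G$, the coefficient of $\operatorname{cyc}\mathsf R(1,1)$ at a unipotent parameter $(\Phi,\Sigma)$ with $\Phi$ semisimple is the Euler characteristic of $\mathcal B_\Sigma^\Phi$. This is the dimension of the total standard Iwahori–Hecke module of [KL].
* For $GSp_4$, the Springer correspondence of type $C_2$ gives $\operatorname{cyc}(\theta_{10})=[C_{2B}]$. Here $\theta_{10}$ is the cuspidal unipotent character, and $C_{2B}$ is the component left untreated in [Sh3, §5.4].

### 4.2. Wild types

Let $\mathfrak X/\mathcal O$ be the moduli space of all parameters of an arbitrary reductive group with dual group $H$. By [DHKM, §3], it is a disjoint union of open and closed subschemes $H\times^{J_i}X_i$. Here $J_i\subset H$ is smooth with split reductive identity component. The scheme $X_i$ is the space of §1.1 for $J_i^\circ$, with a finite tame action preserving a Borel pair.

Pullback along the smooth surjections $H\times X_i\to H\times^{J_i}X_i$ is injective on cycles and commutes with $\operatorname{sp}$. Parameters in $X_i$ of the same type have conjugate restrictions to inertia in $\mathfrak X$. So the cycle $[\mathfrak X_\tau]$ of any inertial type pulls back to a sum of type cycles on the $X_i$. Theorem A now gives the following.

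**Corollary 4.1.** *The pullback of $[\mathfrak X_\tau]$ has a unique expansion $\sum c_\tau(i,w,t)\,\zeta_{i,K}(w,t)$. A relation $\sum a_\tau\operatorname{sp}[\mathfrak X_\tau]=0$ holds if and only if the numbers $\sum_\tau a_\tau c_\tau(i,w,t)$ sum to zero over every fibre of every map $\mathcal P_{i,K}\to\mathcal P_{i,k}$.*

## 5. Proof of Theorem D

Take $E$ large enough that the irreducible components of both fibres of $X_{\mathcal O_E}$ are geometrically irreducible. Fix a square root $q^{1/2}\in\mathcal O_E$ congruent to $1$.

### 5.1. The components

Closed points of $\operatorname{Spec}R[1/\ell]$ are given by *lifts*, meaning parameters over finite extensions $\mathcal O'$ of $\mathcal O_E$ with trivial reduction. Call a lift *good* if $X_K$ is smooth at it. A good lift lies on a unique irreducible component of $\operatorname{Spec}R[1/\ell]$.

By flatness, each component of $\operatorname{Spec}R[1/\ell]$ dominates a component of $X_E$. So it contains good lifts in any prescribed dense open subset of that component. Write $\rho\sim\rho'$ if two good lifts lie on the same component. This holds whenever both factor through one homomorphism from $R$ to a domain.

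Fix a strictly dominant cocharacter $\mu$ of $T$. For a good lift $\rho$ we have two moves.

* For $h\in H(\mathcal O')$, we have $\rho\sim h\rho h^{-1}$. Use the universal conjugate over the $\ell$-adic completion of $\mathcal O'[H]$, which is a domain.
* If $\rho$ takes values in $B$ and $0\neq z\in\mathcal O'$, then $\rho\sim\mu(z)\rho\mu(z)^{-1}$. Use the corresponding family over the $\ell$-adic completion of $\mathcal O'[z]$.

**Lemma 5.1.** *Suppose a good lift $\rho$ is $H(K)$-conjugate to $\rho_0=(\Phi_0,s\exp N_0)$, with $\Phi_0,s\in T(K)$ and $N_0\in\operatorname{Lie}U_K$. Then $\rho\sim(\Phi_0,s\exp N)$ for arbitrarily small elements $N\in\operatorname{Ad}(T(K))N_0$.*

*Proof.* By the Iwasawa decomposition and the first move, we may assume $\rho=na\rho_0(na)^{-1}$ with $n\in U(K)$ and $a\in T(K)$. Apply the second move with $z$ so small that $\mu(z)n\mu(z)^{-1}\in U(\mathcal O)$. Remove this element by the first move. The result is the conjugate of $\rho_0$ by $\mu(z)a$. ∎

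A point of $\operatorname{Spec}R^t[1/\ell]$ is conjugate to some $(\Phi_0,t)$ with $\Phi_0\in T(K)$. By Lemma 5.1, every component contains a good lift in the family $\{(\Phi_0,t)\}$ over the formal completion of $T$ at $1$. This family is irreducible, so there is exactly one component.

Now let $\tau$ be the class of $\exp N_0$, with $N_0$ nilpotent. Let $\lambda$ be a Jacobson–Morozov cocharacter for $N_0$. Write $Z_H(N_0)=J\ltimes U_0$, where $J$ is reductive and centralizes $\lambda$, and $\lambda$ has positive weights on $\operatorname{Lie}U_0$. After conjugation, $\lambda$ is a dominant cocharacter of $T$, and $T$ contains a maximal torus $T_0$ of $J$.

The parameters with $\Sigma=\exp N_0$ are those with $\Phi\in\lambda(q^{1/2})JU_0$. In each connected component of $J$, a general element $c$ is semisimple, and $\lambda(q^{1/2})c$ has no eigenvalue $1$ on $\operatorname{Lie}U_0$. The second condition is open, and it holds for $c$ of finite order. For such general $c$, every element of $\lambda(q^{1/2})cU_0$ is $U_0$-conjugate to $\lambda(q^{1/2})c$.

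Thus any component of $\operatorname{Spec}R^1[1/\ell]$ of type $\tau$ contains a good lift conjugate to $(\lambda(q^{1/2})c,\exp N_0)$, with $c\in J$ semisimple. All eigenvalues of $c$ are congruent to $1$, so $c^{\ell^i}\to1$. The image of $c$ in $\pi_0J$ therefore has $\ell$-power order, and it is trivial by $(*)$. After conjugation, $c\in T_0(\mathcal O)$ and $\bar c=1$.

Let $\mathfrak v\subset\operatorname{Lie}U$ be the sum of the root spaces with $\alpha|_{T_0}=1$ and $\langle\alpha,\lambda\rangle=2$. It contains $\operatorname{Ad}(T)N_0$. For a fixed large $i$, consider the family of lifts
$$\big(\lambda(q^{1/2})c,\ \exp(\ell^iN)\big)$$
over the formal completion of $T_0\times\mathfrak v$ at $(1,0)$. This family is irreducible. By Lemma 5.1, it contains a good lift from every component of type $\tau$. So there is at most one such component.

Let $C_\tau$ be the component of $X_K$ whose stratum contains $(\lambda(q^{1/2}),\exp N_0)$. It contains the lifts $(\lambda(q^{1/2}),\exp z^2N_0)$ for small $z$. So there is exactly one component of type $\tau$, and it lies over $C_\tau$. The same argument applies after any finite extension of $E$. This proves (1).

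### 5.2. The cycles

Pull cycles back along the flat map $\operatorname{Spec}R\to X_{\mathcal O_E}$. This commutes with $\operatorname{sp}$, and it preserves reducedness by excellence. By §5.1, $[C_\tau]$ pulls back to $[R_\tau]$, and the other components of unipotent type pull back to zero.

Since $W_t=1$, the cycle $\zeta_K(1,t)$ pulls back to $[R_t]$. The coefficient of $C_\tau$ in $\zeta_K(1,1)$ is the Lefschetz number of $\lambda(q^{1/2})^{-1}$ on $\mathcal B_{\exp N_0}$. The connected group $\lambda(\mathbb G_m)$ preserves this variety, and its odd cohomology vanishes [DLP]. So that coefficient is $b_\tau$. Theorem A(2) now gives
$$[R_t/\varpi]=\sum_\tau b_\tau[R_\tau/\varpi].$$

For linear independence, put $\mathcal I_\tau=IC(\tau,\Lambda)[-\dim\tau]$. The sheaf $IC(\tau,\Lambda)$ is one of the summands $IC_{1,\epsilon}$ over $K$. The action of $W$ on $\mathcal S_1$ is defined over $\mathcal O$, so $\Psi$ takes $IC_{1,\epsilon}$ over $K$ to $IC_{1,\epsilon}$ over $k$. Hence the perverse sheaves
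$$\Psi\mathcal I_\tau[\dim\tau]=IC(\tau_k,\mathcal L_\tau)$$
are simple and pairwise non-isomorphic.

The class $\tau_k$ lies in the special fibre of the closure of $\tau$, so $\dim\tau_k\le\dim\tau$. The section $1$ of $\mathcal H^0(\mathcal I_\tau)$ gives a $u$-invariant section of $\mathcal H^0(\Psi\mathcal I_\tau)$ that is nonzero at every point of that special fibre. It follows that $\dim\tau_k=\dim\tau$ and that $\mathcal L_\tau$ is constant. In particular, $\tau\mapsto\tau_k$ is injective.

By Theorem C, $\operatorname{sp}[\mathcal I_\tau]$ contains each component of type $\tau_k$ with positive coefficient. Its other terms have types of smaller dimension.

Every unipotent $x\in H(k)$ satisfies $x^q=x$. Indeed, this equation holds on the generic fibre of the flat scheme $\widetilde Y_t$, whose special fibre maps onto the unipotent variety. So some component of type $\tau_k$ contains $\{1\}\times\tau_k$, and therefore passes through the trivial parameter.

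By triangularity, the pullbacks of the $\operatorname{sp}[\mathcal I_\tau]$ to $R/\varpi$ are linearly independent. They lie in the span of the $[R_\tau/\varpi]$, and the two families have the same size. This proves (2).

### 5.3. The modules

By [BLGHT, Lemma 3.3], completed tensor products of geometrically integral flat complete local $\mathcal O_E$-algebras are geometrically integral. So the components of the two generic fibres are given by the domains
$$P_{\boldsymbol\tau}=P\,\widehat\otimes\,\widehat{\textstyle\bigotimes}_vR_{\tau_v},\qquad P_{\mathbf t}=P\,\widehat\otimes\,\widehat{\textstyle\bigotimes}_vR_{t_v}.$$
These all have the same dimension.

Their cycles mod $\varpi$ are the exterior products of $[P/\varpi]\neq0$ with the cycles in (2). The exterior product is injective on the tensor product of the cycle spaces, because each component of a product of integral schemes dominates each factor. So the $[P_{\boldsymbol\tau}/\varpi]$ are linearly independent, and
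$$[P_{\mathbf t}/\varpi]=\sum_{\boldsymbol\tau}\Big(\prod_v b_{\tau_v}\Big)[P_{\boldsymbol\tau}/\varpi].$$

Let $m_{\boldsymbol\tau}$ and $m_{\mathbf t}$ be the generic multiplicities of $M^1$ and $M^t$. Both modules are $\varpi$-torsion-free, so
$$\sum_{\boldsymbol\tau} m_{\boldsymbol\tau}[P_{\boldsymbol\tau}/\varpi]=[M^1/\varpi]=[M^t/\varpi]=m_{\mathbf t}[P_{\mathbf t}/\varpi].$$
Comparing coefficients proves (3). ∎

## 6. Taylor's lemma fails for $GSp_6$

**Proposition 6.1.** *Let $H=GSp_6$, $\ell\ge7$ and $q\equiv1\pmod\ell$. Let $\bar C$ be the component of $X_k$ whose stratum contains the points $(1,\Sigma)$ with $\Sigma$ unipotent of Jordan type $(4,2)$. Then $\bar C$ lies in the reductions of both $C_{(6)}$ and $C_{(4,2)}$. Hence some minimal prime of $R^1/\varpi$ contains two minimal primes of $R^1$.*

*Proof.* The standard block diagonal parameter $(\lambda(q^{1/2}),\exp N_0)$ of type $(4,2)$ reduces to a point in the stratum of $\bar C$. Since $(\Sigma-1)^4=0$ on $C_{(4,2)}$, its reduction has no component of type $(6)$. It must therefore contain $\bar C$.

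For $C_{(6)}$ we construct a suitable lattice. On $K^6$, with basis $e_0,\dots,e_5$, put
$$Ne_i=e_{i+1}\ \ (e_6=0),\qquad \Phi e_i=q^ie_i,\qquad\omega(e_i,e_{j})=(-1)^i\delta_{i+j,5}.$$
Then $(\Phi,\exp N)\in C_{(6)}(K)$. Put $Q=q^2$, $\kappa=q+q^{-1}$ and $\eta=(Q-1)^2$. Define
$$v=-\kappa\eta^2e_0-\kappa\eta e_2+e_4,\qquad \mathcal V=\mathcal O[\Phi]v\oplus\mathcal O[\Phi]Nv.$$
Direct calculation gives $(\Phi-1)(\Phi-Q)(\Phi-Q^2)v=0$ and
$$N^2v=\Big((Q-1)(\Phi-1)-\frac{q+1}{q^3}(\Phi-1)(\Phi-Q)\Big)v.$$
Since $\Phi N=qN\Phi$, the lattice $\mathcal V$ is stable under $\Phi^{\pm1}$ and $N$.

Both summands of $\mathcal V$ are isotropic. For a polynomial $f$,
$$\omega(f(\Phi)v,Nv)=-\kappa\eta^2\,I(f),\qquad I(f)=f(1)-\kappa f(Q)+f(Q^2).$$
The values of $I/(q-1)^2$ at $1$, $z-1$ and $(z-1)^2$ are
$$-\frac1q,\qquad \frac{(q+1)(Q+1)}q,\qquad (q+1)^2\big((Q+1)^2-\kappa\big).$$
They are integral, and the last is congruent to $8$. So the reduction of $I/(q-1)^2$ is nonzero on the socle of $k[z]/(z-1)^3$. The adjoint of $\Phi$ is $q^5\Phi^{-1}$, so a multiple of $\omega$ is a perfect pairing on $\mathcal V$. We obtain an $\mathcal O$-point of the closure of $C_{(6)}$. Call its reduction $\bar\rho$.

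The operators $x=\bar N$ and $y=\bar\Phi-1$ commute. The two relations above and a dimension count give
$$\mathcal V\otimes k\cong k[x,y]/(x^2+2y^2,\ y^3).$$
So $\bar N$ has Jordan type $(4,2)$. No nonzero linear combination of $\bar N$ and $\log\bar\Phi$ has square zero, because $x^2+2y^2$ is not the square of a linear form.

On the stratum of type $(6)$ in $X_k$, we have $\Sigma=\exp N$ and $\Phi=z\exp(aN+bN^3+cN^5)$, with $z=\operatorname{tr}(\Phi)/6$. Thus $(\log(\Phi/z)-aN)^2=0$. The existence of a point $[a_1:a_2]\in\mathbb P^1$ with $(a_1N+a_2\log(\Phi/z))^2=0$ is a closed condition. Therefore $\bar\rho$ lies on no component of type $(6)$.

The reduction of $C_{(6)}$ is a union of components of $X_k$, and it contains $\bar\rho$. The only symplectic partitions dominating $(4,2)$ are $(4,2)$ and $(6)$. So this reduction contains the component of type $(4,2)$ whose stratum contains $\bar\rho$. The path $s\mapsto(\exp(s\log\bar\Phi),\exp\bar N)$ shows that this component is $\bar C$.

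Finally, $\bar C$ passes through the trivial parameter, which gives the last assertion. ∎
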